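\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hZ}{\hat{\mathbb{Z}}}
\newcommand{\oF}{\bar{\mathbb{F}}}
\newcommand{\Fn}{\mathbb{F}_{q^n}}
\newcommand{\Ql}{\bar{\mathbb{Q}}_{\ell}}
\newcommand{\Lh}{\mathcal{L}}
\newcommand{\Nh}{\mathcal{N}}
\newcommand{\Xh}{\mathcal{X}}
\newcommand{\chEt}{\mathrm{c}\hat{\mathrm{Et}}\,}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\tr}{\mathrm{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\begin{document}
\title[Open homomorphisms of fundamental groups]{Open homomorphisms between fundamental groups of curves over finite fields}
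\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hom-form of Grothendieck's anabelian conjecture for hyperbolic curves over finite fields and for global function fields: every open homomorphism of fundamental groups, or of absolute Galois groups, over the Galois group of the constants is geometric. No condition is imposed on decomposition groups. This determines the homotopy fixed points with open image of the \'etale topological type of a constant proper hyperbolic curve over a global function field. The proof compares the zeros of abelian $L$-functions on the two curves.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a proper curve of genus at least two over a field $K$ with separable closure $K^s$ and absolute Galois group $G_K$. Quick \cite{quick} constructs a continuous model $\chEt X_{K^s}$ for the Galois action on the \'etale topological type, and identifies $\pi_0(\chEt X_{K^s})^{hG_K}$ with the set of conjugacy classes of sections of $\pi_1X\to G_K$. The question behind his construction, which goes back to Grothendieck \cite{grothendieck}, is which of these homotopy fixed points come from rational points. Suppose now that $K$ is the function field of a curve over $\F_q$ and that $X$ is the base change of a curve $C$ over $\F_q$. Then a section is a homomorphism
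$$G_K\longrightarrow \pi_1C$$
over $G_{\F_q}$. The homomorphisms which factor through the free profinite group $G_{\F_q}$ need not come from points. For those with open image, the question is the Hom-form of the anabelian conjecture over finite fields.

In this paper we prove that conjecture, together with its affine and birational versions. Fix a prime $p$ and an algebraic closure $\oF$ of $\F_p$. Let $L$ be a global function field of characteristic $p$. We call a Galois extension $\Omega$ of $L$ containing $\oF$ {\em admissible} if some finite subextension has genus at least two and if, for every finite subextension $L'$, all unramified abelian extensions of $L'\oF$ of degree prime to $p$ lie in $\Omega$. A homomorphism of profinite groups is {\em open} if it is continuous with open image. An embedding of fields is {\em separable} if its target is separable algebraic over its image.

\begin{theorem}\label{main}
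Let $K$ and $L$ be global function fields of characteristic $p$, with $\oF\subset K^s$, and let $\Omega/L$ be admissible. Let
$$\varphi:G_K\longrightarrow \Gal(\Omega/L)$$
be an open homomorphism which commutes with the projections to $\Gal(\oF/\F_p)$. Then there is a unique separable embedding $\iota:\Omega\to K^s$ such that $\sigma\circ\iota=\iota\circ\varphi(\sigma)$ for all $\sigma\in G_K$. In particular $\iota(L)\subset K$.
\end{theorem}

For $\Omega=L^s$ this is the birational Hom-conjecture for function fields. Smaller extensions give the conjecture for curves.

\begin{cor}\label{curves}
Let $U$ and $X$ be smooth geometrically connected curves over $\F_q$, affine or proper, with $X$ hyperbolic. Let $\Pi$ denote the \'etale, the tame, or the geometrically prime-to-$p$ fundamental group. Then every open homomorphism $\Pi(U)\to\Pi(X)$ over $G_{\F_q}$ is induced, up to conjugation in $\Pi(X)$, by a dominant $\F_q$-morphism $U\to X$. This morphism is unique up to powers of Frobenius.
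\end{cor}

For {\em isomorphisms} these statements are known, even without the compatibility with the constants. They are due to Uchida \cite{uchida} for function fields, Tamagawa \cite{tamagawa} for affine curves, Mochizuki \cite{mochizuki2} for proper curves, and Sa\"idi and Tamagawa \cite{st1} in the prime-to-$p$ case. Each of these proofs begins by recovering the decomposition groups, with a criterion that does not pass through a homomorphism. Accordingly, the closest earlier work on homomorphisms assumes a local theory. Sa\"idi and Tamagawa \cite{st2} prove the birational Hom-form under conditions on the images of decomposition and inertia groups. Creutz and Voloch \cite{cv2} relate homomorphisms $\pi_1D\to\pi_1C$ which respect decomposition groups to the descent obstruction, and obtain the conjecture for them in special cases. To our knowledge, the proper case was open even under that assumption. In characteristic zero, the Hom-form for curves is Mochizuki's theorem \cite{mochizuki1}, and a proof of the analogue of the birational statement for number fields has been announced in \cite{openai}. Our methods need a Frobenius endomorphism, and they do not address the section conjecture over number fields.

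We now outline the proof, and with it the paper. A surjection $\pi_1D\to\pi_1C$ gives, by Tate's theorem, a homomorphism of Jacobians with profinite coefficients. On $\Fn$-points it agrees with an actual homomorphism $h_n$, whose degree may be of size $q^n$. The only nonabelian information we use is that $L(C,\chi)$ divides $L(D,\chi\circ h_n)$ for unramified characters $\chi$.

For a positive proportion of $\chi$, all zeros of $L(C,\chi)$ lie close to one point. The positivity of the Fej\'er kernel then forces one of the first few power sums of the zeros of $L(D,\chi\circ h_n)$ to be correlated with the zeros of $L(C,\chi)$. We show that a correlation of the $k$th power sum has only one possible source: $h_n$ must send a positive proportion of the effective divisors of degree $k$ on $D$ to effective classes on $C$. A pigeonhole argument on the Frobenius twists of $h_n$ turns this numerical statement into a morphism $D\to C$. All this is done in Section 2. In Section 3 we apply it to a cofinal system of coverings and prove Theorem \ref{main}. We then return to homotopy fixed points, and show in addition that the Brauer--Manin obstruction is the only obstruction to weak approximation on constant curves of genus at least two.

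Several ingredients have models elsewhere. The use of a positive trigonometric kernel is that of Drinfeld and Vl\u{a}du\c{t} \cite{dv}. Equidistribution through convolution is due to Katz \cite{katz} and to Forey, Fres\'an and Kowalski \cite{ffk}, and the Tannakian group of a curve in its Jacobian is known, see \cite{ffk} and the references there. The dictionary between characteristic cycles and weights was developed by Kr\"amer \cite{kraemer} over $\C$. Dirichlet approximation was used for a local-global problem on tori by Bartolome, Bilu and Luca \cite{bbl}. For isomorphisms, the recovery of a curve from the points of its Jacobian or from abelian $L$-functions appears in the work of Zilber \cite{zilber} and of Booher and Voloch \cite{bv}.

\section{Homomorphisms of Jacobians over finite fields}

In this section curves are smooth, projective and geometrically connected over $\F_q$. We write $\bar X$ for the base change of an $\F_q$-variety $X$ to $\oF$, and $F$ for its $q$-Frobenius endomorphism. Implied constants never depend on $n$.

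For a curve $C$ of genus $g$ we write $\Pic_C=\coprod_m\Pic^m_C$ and $J_C=\Pic^0_C$. There is a rational divisor class of degree one, and we use it to identify $\Pic^m_C$ with $J_C$ when convenient. Let $W_k\subset\Pic^k_C$ be the image of the symmetric power $C^{(k)}$. For $1\le k\le g-1$, no nonzero translation preserves $W_k$, since it would preserve the theta divisor $W_{g-1}$.

\subsection{Approximation by morphisms}

We first show that a morphism to an abelian variety which sends many $\Fn$-points into a given subvariety agrees on many of them with a morphism into that subvariety, at least modulo a stabilizer.

\begin{lemma}\label{generic}
Let $A$ be an abelian variety over $\F_q$ and $Y\subset A$ a geometrically integral closed subvariety which is preserved by no nonzero point of $A(\oF)$. There are integers $m,r\geq1$ and a dense open subset $U\subset Y^{m+1}$ with the following properties.

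{\rm (a)} If $(y_0,\dots,y_m)$ is a geometric point of $U$ and $y_i+a\in Y$ for all $i$, then $a=0$.

{\rm (b)} If $0\le j_0<\dots<j_m$ have consecutive differences at least $r$, then $(F^{j_0}y,\dots,F^{j_m}y)\in U$ for all $y$ in a dense open subset of $Y$.
\end{lemma}
\begin{proof}
Let $y_0,y_1,\dots$ be independent generic points of $Y$. The decreasing closed sets $\bigcap_{i\le m}(Y-y_i)$ become equal to some $T$ for large $m$. Then $T+y_{m+1}\subset Y$, and $y_{m+1}$ is generic over a field of definition of $T$. Hence $T+Y\subset Y$ and $T=\{0\}$. The condition in (a) is constructible, so it holds on a dense open subset $U$.

Choose a dense affine open subset $Y_0\subset Y$ and a finite surjection $Y_0\to\A^d$ over $\F_q$. The image of $Y_0^{m+1}\setminus U$ lies in the zero set of a nonzero polynomial $P(t_0,\dots,t_m)$, where each $t_i$ is a $d$-tuple of variables. If $q^r>\deg P$, the substitution $t_i=t^{q^{j_i}}$ sends distinct monomials of $P$ to distinct monomials. This proves (b).
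\end{proof}

\begin{prop}\label{approx}
Let $V$ be a smooth projective geometrically connected variety of dimension $v\ge1$ and $A$ an abelian variety, both over $\F_q$. Let $X\subset\bar A$ be closed. For $n$ in an infinite set $\Nh$ let $h_n:V\to A$ be an $\F_q$-morphism, and assume that the proportion of $x\in V(\Fn)$ with $h_n(x)\in X$ does not tend to zero.

Then there are $c>0$ and an irreducible closed subset $Y\subset X$, with field of definition $\F_{q^e}$ and reduced stabilizer $S$, such that the following holds for infinitely many $n\in\Nh$. We have $e\mid n$, and there is an $\F_{q^e}$-morphism $f_n:V\to Y/S\subset A/S$ which agrees with $h_n$ modulo $S$ on at least $cq^{nv}$ points of $V(\Fn)$.
\end{prop}
\begin{proof}
Let $Y$ be minimal among the closed subsets of $X$ which satisfy the assumption. Then $Y$ is irreducible, and for every proper closed subset of $Y$ the proportion tends to zero. After shrinking $\Nh$, there is $c>0$ such that $h_n(x)\in Y$ for at least $2cq^{nv}$ points $x\in V(\Fn)$. If $e\nmid n$, then the $\Fn$-points on $Y$ lie in the intersection of $Y$ with a different conjugate of $Y$. So $e\mid n$ for large $n\in\Nh$. We may therefore replace $q$ by $q^e$, and $(A,Y)$ by $(A/S,Y/S)$. Now Lemma \ref{generic} provides $m$, $r$ and $U$. Let $Z\subset A^m$ be the image of
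$$\Delta:Y^{m+1}\to A^m,\qquad (y_0,\dots,y_m)\mapsto(y_1-y_0,\dots,y_m-y_0).$$

Let $\Gamma$ be the finitely generated group of $\F_q$-morphisms $V\to A$. Fix a projective embedding of $V$ and a symmetric very ample line bundle $\Lh$ on $A$. The degree of $\beta^*\Lh$ is a nonnegative quadratic form $\|\beta\|^2$ on $\Gamma_{\R}=\Gamma\otimes\R$, and $\|F\beta\|^2=q\|\beta\|^2$. Since $F^n-1$ is an isogeny, it acts invertibly on $\Gamma_{\R}$. Put $\vartheta=(F^n-1)^{-1}h_n\in\Gamma_{\R}$.

Fix $\epsilon>0$. Cover the compact torus $\Gamma_{\R}/\Gamma$ by finitely many sets, say $R$ of them, of diameter less than $\epsilon$. Among the indices $0,r,2r,\dots,mRr$ there are $j_0<\dots<j_m$ such that all $F^{j_i}\vartheta$ lie in the same set. Choose $\gamma_i\in\Gamma$ with $\|(F^{j_i}-F^{j_0})\vartheta-\gamma_i\|<\epsilon$ and put
$$\beta_i=(F^{j_i}-F^{j_0})h_n-(F^n-1)\gamma_i,\qquad \beta=(\beta_1,\dots,\beta_m):V\to A^m.$$
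Then $\|\beta_i\|\le 2\epsilon q^{n/2}$, and for $x\in V(\Fn)$ we have
$$\beta_i(x)=F^{j_i}h_n(x)-F^{j_0}h_n(x).$$
The tuple $(j_i)$ lies in a finite set which does not depend on $n$. By Lemma \ref{generic}(b) and the minimality of $Y$, for large $n$ there are at least $cq^{nv}$ points $x\in V(\Fn)$ with $(F^{j_i}h_n(x))_i\in U$. Call these points good. They satisfy $\beta(x)\in\Delta(U)$.

The set $Z$ is cut out by sections of $(\Lh^{\boxtimes m})^{\otimes d}$ for some fixed $d$. If $\beta(V)\not\subset Z$, the good points lie on an effective divisor of $V$ of degree $d\sum\|\beta_i\|^2\le4dm\epsilon^2q^n$. The number of $\Fn$-points of such a divisor is at most its degree times $\#\mathbb{P}^{v-1}(\Fn)$, hence at most $8dm\epsilon^2q^{nv}$. We choose $\epsilon$ so that $8dm\epsilon^2<c$. Then $\beta(V)\subset Z$.

By Lemma \ref{generic}(a), $\Delta^{-1}\Delta(U)=U$ and $\Delta$ is injective on geometric points of $U$. Since $\Delta$ is proper, $\Delta(U)$ is open in $Z$ and $U\to\Delta(U)$ is a finite universal homeomorphism. Let $V_0=\beta^{-1}\Delta(U)$, and for $x\in V_0(\oF)$ let $y_0(x)$ be the first coordinate of the point of $U$ above $\beta(x)$. Then $x\mapsto F^sy_0(x)$ is given by an $\F_q$-morphism $V_0\to Y$ for all large $s$. It extends to a morphism $f_n$ on $V$, because $V$ is smooth and $Y$ is closed in an abelian variety. At a good point $y_0(x)=F^{j_0}h_n(x)$. Taking $s\equiv-j_0$ modulo $n$, we get $f_n(x)=h_n(x)$ there.
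\end{proof}

We will apply this with $V=D^{(k)}$ for a curve $D$. A morphism from $D^{(k)}$ to an abelian variety factors through $\Pic^k_D$, so it has a linear part, which is a homomorphism on $J_D$.

\begin{lemma}\label{bounded}
Let $\eta:D^{(k)}\to A$ be a morphism to an abelian variety over $\Fn$ which vanishes on at least $cq^{nk}$ points of $D^{(k)}(\Fn)$. If $n$ is large in terms of $D$, $k$ and $c$, then the linear part of $\eta$ vanishes on $M\cdot J_D(\Fn)$, where $M=\lceil2/c\rceil!$.
\end{lemma}
\begin{proof}
Let $I$ be the image of $J_D(\Fn)$ under the linear part. By Weil's theorem, a unitary character of $\Pic_D(\Fn)$ which is nontrivial on $J_D(\Fn)$ has sum $O(q^{nk/2})$ over the effective divisors of degree $k$. Summing over the characters of $I$, we see that $\eta$ has at most $\#D^{(k)}(\Fn)/\#I+O(q^{nk/2})$ rational zeros. Hence $\#I\le2/c$ for large $n$.
\end{proof}

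\begin{lemma}\label{summand}
Let $C$ have genus $g\ge2k$, and let $Y\subset\bar J_C$ be an irreducible curve whose $k$-fold sum $Y+\dots+Y$ is a translate of $W_k$. Then $Y$ is a translate of $C$.
\end{lemma}
\begin{proof}
After a translation, $Y\subset\Pic^1_C$ and the sum equals $W_k$. Let $y,y'\in Y$ and $z,z'\in Y^{k-1}$ be independent generic points. The sum of $y$ and the coordinates of $z$ is generic in $W_k$. It is therefore the class of a unique effective divisor $E(y,z)$, whose $k$ points are algebraically independent over $\oF$ and algebraic over $\oF(y,z)$. The divisor $E(y,z)+E(y',z')$ is generic of degree $2k\le g$, so it does not move. Hence it equals the linearly equivalent divisor $E(y,z')+E(y',z)$.

It follows that each point of $E(y,z)$ is algebraic over $\oF(y)$ or over $\oF(z)$. Counting transcendence degrees, exactly one point $P$ is of the first kind and the others are of the second. Then $y-P\in J_C$ is algebraic over both fields, so it is constant.
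\end{proof}

\subsection{Convolution powers of a curve}

Let $C$ be a geometrically nonhyperelliptic curve of genus $g\geq 3$, with canonical class $\kappa$, and put $N=2g-2$. Let $\chi$ be a unitary character of $\Pic_C(\Fn)$ which is nontrivial on $J_C(\Fn)$. By Weil's theorem
$$L(C,\chi,T)=\sum_{E\ge0}\chi(E)T^{\deg E}=\det(1-q^{n/2}T\theta_{\chi})$$
for a conjugacy class $\theta_{\chi}$ in the unitary group $\mathrm{U}(N)$. The Riemann--Roch theorem, applied to the coefficient of $T^N$, gives $\det\theta_{\chi}=\chi(\kappa)$. We want to know where the Fourier transforms of the functions $\chi\mapsto s_{\lambda}(\theta_{\chi})$ are large. Here $\lambda$ is a partition with at most $N$ parts, $|\lambda|$ is its size and $s_{\lambda}$ is the Schur polynomial.

Fix a prime $\ell\ne p$ and an isomorphism $\Ql\cong\C$. We use the theory of weights, the decomposition theorem and the hard Lefschetz theorem from \cite{bbd}. A complex on an abelian variety over $\oF$ is {\em negligible} if all its simple perverse constituents have Euler characteristic zero. We also need two further results.

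(T) Modulo negligible complexes, the convolution $M*M'=R(+)_*(M\boxtimes M')$ makes the semisimple perverse sheaves of geometric origin on an abelian variety over $\oF$ a semisimple neutral Tannakian category. The dimension of an object is its Euler characteristic, and its dual is the pullback by $-1$ of its Verdier dual. See \cite{weissauer} and \cite{ffk}.

(CC) A complex $M$ on a smooth projective variety $V$ over $\oF$ has a characteristic cycle $\CC(M)$ on $T^*V$, of dimension $\dim V$. It is additive in $M$, lies over the support of $M$, and is effective if $M$ is perverse. Its intersection number with the zero section is the Euler characteristic of $M$. See \cite{saito1}, and \cite{uyz} for $\ell$-adic coefficients. Let $\pi:V'\to V$ be a morphism of smooth projective varieties, and suppose that the zero locus of $d\pi:V'\times_VT^*V\to T^*V'$ has an image of dimension at most $\dim V$ in $T^*V$. Then $\CC(R\pi_*\Ql[\dim V'])$ is the pushforward to $T^*V$ of the refined pullback of the zero section under $d\pi$. This is Saito's direct image formula \cite{saito2}.

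Let $\delta=\Ql[1](1/2)$ on $C\subset\Pic^1_C$. The Schur functor $S_{\lambda}\delta$ is a direct summand of $\delta^{*|\lambda|}$. It is a pure complex of weight zero on $\Pic_C^{|\lambda|}$. Let $P_{\lambda}$ be the sum of the nonnegligible geometric isotypic components of its zeroth perverse cohomology sheaf. This perverse sheaf is defined over $\F_q$ and pure of weight zero. We write $t_{\lambda}$ for its trace function on $\Fn$-points.

\begin{lemma}\label{fourier}
Over $\oF$, the complex $S_{\lambda}\delta$ is the direct sum of $P_{\lambda}$ and a negligible complex. For $\chi$ as above we have $\sum_yt_{\lambda}(y)\chi(y)=s_{\lambda}(\theta_{\chi})$.
\end{lemma}
\begin{proof}
Both sides of the formula are multiplied by $z^{|\lambda|}$ when $\chi$ is multiplied by $z^{\deg}$. So we may assume that $\chi$ has finite order. Let $\Lh_{\chi}$ be the associated character sheaf. By the K\"unneth formula, $M\mapsto H^*(M\otimes\Lh_{\chi})$ is a symmetric monoidal functor. It sends $\delta$ to an $N$-dimensional space in degree zero, on which Frobenius has the eigenvalues of $\theta_{\chi}$. So it sends $S_{\lambda}\delta$ to a space in degree zero with Frobenius trace $s_{\lambda}(\theta_{\chi})$.

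Let $P[i]$ be a geometric summand of $S_{\lambda}\delta$, with $P$ simple perverse. The cohomology of $P\otimes\Lh_{\chi}$ is concentrated in the single degree $i$, and its Euler characteristic is that of $P$, because $\Pic^{|\lambda|}_C$ is proper. If $P$ is negligible, this cohomology therefore vanishes. Otherwise hard Lefschetz gives $i=0$. Both claims now follow, the second from the trace formula.
\end{proof}

Let $\omega$ be a geometric generic point of the affine space $H^0(\bar C,\Omega^1)$. By Bertini's theorem its divisor consists of $N$ distinct points $x_1,\dots,x_N$. We may number them so that $x_1,\dots,x_{g-1}$ are independent generic points of $C$. Indeed, the pairs consisting of $g-1$ general points and a nonzero form vanishing at them make up a variety of dimension $g$ which is quasi-finite over $H^0(\bar C,\Omega^1)$.

The cotangent bundle of $\Pic^m_C$ is trivial with fibre $H^0(\bar C,\Omega^1)$. For a complex $M$ on $\Pic^m_C$, let $\gamma(M)$ be the fibre of $\CC(M)$ over $\omega$. This is a zero-cycle on the support of $M$, and we regard it as an element of the group ring of the group of geometric points of $\Pic_C$. If $M$ is perverse, then $\gamma(M)$ is effective and its degree is the Euler characteristic of $M$. So $\gamma$ vanishes on negligible complexes.

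\begin{lemma}\label{cycle}
We have $\gamma(P_{\lambda})=s_{\lambda}([x_1],\dots,[x_N])$.
\end{lemma}
\begin{proof}
Since $\delta$ is a sheaf placed in odd degree, $\Lambda^i\delta$ is geometrically the direct image of $\Ql[i]$ under $C^{(i)}\to\Pic^i_C$. Hence
$$\Lambda^{i_1}\delta*\dots*\Lambda^{i_s}\delta=R\pi_*\Ql[m],\qquad \pi:C^{(i_1)}\times\dots\times C^{(i_s)}\to\Pic^m_C,$$
where $m=\sum i_j$. The cotangent space of $C^{(i)}$ at $E$ is $H^0(\Omega^1|_E)$, and the pullback of a form to this space is its restriction to $E$. So the pullback under $\pi$ of a nonzero form vanishes at $(E_1,\dots,E_s)$ exactly if each $E_j$ is contained in the divisor of the form. There are finitely many such points, and the zero form contributes only a part of the zero section. Thus the direct image formula applies.

For $\omega$ the zero scheme is a product of schemes of subdivisors of the reduced divisor $x_1+\dots+x_N$, so it is reduced. Therefore $\gamma(R\pi_*\Ql[m])$ is the product of the elementary symmetric polynomials $e_{i_j}([x_1],\dots,[x_N])$. The dual Jacobi--Trudi identity expresses the class of $S_{\lambda}\delta$ in terms of the $\Lambda^i\delta$ by the same integral polynomial that expresses $s_{\lambda}$ in terms of the $e_i$. The additivity of $\gamma$ finishes the proof.
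\end{proof}

\begin{prop}\label{support}
The perverse sheaf $P_{\lambda}$ is geometrically simple. If $|\lambda|=k+jN$ with $1\le k\le g-1$ and $j\ge0$, then its support contains $W_k+j\kappa$.
\end{prop}
\begin{proof}
Let $G\subset\GL_N$ be the Tannakian group of $\delta$. Then $P_{\lambda}$ corresponds to the Schur functor $S_{\lambda}$ of the standard representation. For the first claim it suffices to show $G\supset\SL_N$, and we follow Larsen's well-known argument.

As $C$ is not hyperelliptic, the difference map $C\times C\to J_C$ contracts the diagonal and is injective elsewhere. The convolution of $\delta$ with its dual is therefore the sum of the unit object and one simple perverse sheaf. This means that $\mathfrak{sl}_N$ is an irreducible $G$-module. Hence the Lie algebra of $G$ either contains $\mathfrak{sl}_N$ or consists of scalars.

Suppose it consists of scalars, so that $G$ has finite image in $\mathrm{PGL}_N$. The map $C^{(N)}\to\Pic^N_C$ is a projective bundle away from $\kappa$, so the determinant corresponds to the skyscraper sheaf at $\kappa$. The representations $\mathrm{Sym}^{mN}\otimes\det^{-m}$ factor through the finite image of $G$ and have only finitely many irreducible constituents altogether. Their cycles $\gamma$ are thus supported on one finite set. But by Lemma \ref{cycle} they contain the points $m(Nx_1-\kappa)$, which are all distinct. This contradiction proves the first claim.

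Among the partitions of $k+jN$ with at most $N$ parts, $((j+1)^k,j^{N-k})$ is the smallest in the dominance order. The corresponding monomial therefore occurs in $s_{\lambda}$, and all coefficients of $s_{\lambda}$ are nonnegative. By Lemma \ref{cycle}, the support of $P_{\lambda}$ contains $x_1+\dots+x_k+j\kappa$, which is a generic point of $W_k+j\kappa$.
\end{proof}

Let $d$ be the dimension of the support of $P_{\lambda}$. Since $P_{\lambda}$ is an intermediate extension and pure of weight zero, its support has a finite stratification for which
\begin{equation}\label{stalks}
t_{\lambda}=\begin{cases}O(q^{-nd/2})&\text{on the dense stratum,}\\ O(q^{-n(s+1)/2})&\text{on any other stratum of dimension }s.\end{cases}
\end{equation}
In particular $\sum_y|t_{\lambda}(y)|=O(q^{ng/2})$.

\subsection{Zeros of $L$-functions}

We can now prove the main result of this section.

\begin{theorem}\label{abelian}
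Let $C$ and $D$ be curves of genera $g\geq3$ and $g'\geq 2$. Assume that $C$ is geometrically nonhyperelliptic and that
\begin{equation}\label{ratio}
r:=\left\lceil\frac{g'-1}{g-1}\right\rceil\le\frac g2.
\end{equation}
Let $\Nh$ be an infinite set of positive integers, and let $B$ be a finite group contained in $J_C(\Fn)$ for all $n\in\Nh$. For $n\in\Nh$ let $h_n:\Pic_D\to\Pic_C$ be a degree preserving homomorphism over $\F_q$ such that:

{\rm (a)} $h_n$ maps $J_D(\Fn)$ onto $J_C(\Fn)/B$;

{\rm (b)} $L(C,\chi,T)$ divides $L(D,\chi\circ h_n,T)$ for every character $\chi$ of finite order of $\Pic_C(\Fn)/B$ which is nontrivial on $J_C(\Fn)$.

Then there is $M\ge1$ such that, for infinitely many $n\in\Nh$, some nonconstant morphism $u_n:\bar D\to\bar C$ satisfies $u_{n*}=h_n$ on $M\cdot J_D(\Fn)$.
\end{theorem}
\begin{proof}
Write $Q=q^n$ and $N'=2g'-2$. Let $\Xh_n$ be the set of unitary characters of $\Pic_C(\Fn)/B$ which are nontrivial on $J_C(\Fn)$. We integrate over $\Xh_n$ against the Haar probability measure of the full character group. The complement of $\Xh_n$ has measure $O(Q^{-g})$. For a function $a$ on $\Pic^k_C(\Fn)$ put $\hat a(\chi)=\sum_ya(y)\chi(y)$. Orthogonality of characters gives
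\begin{equation}\label{parseval}
\int_{\Xh_n}\hat a_1\overline{\hat a_2}=\sum_{b\in B}\sum_ya_1(y+b)\overline{a_2(y)}+O\Big(Q^{-g}\sum_y|a_1(y)|\sum_y|a_2(y)|\Big).
\end{equation}
For $\chi\in\Xh_n$ the character $\chi\circ h_n$ is nontrivial on $J_D(\Fn)$ by (a), so it has a class $\theta'_{\chi}$ in $\mathrm{U}(N')$. Multiplying $\chi$ by $z^{\deg}$ multiplies both $\theta_{\chi}$ and $\theta'_{\chi}$ by $z$. So (b) says that, for all $\chi\in\Xh_n$, the eigenvalues of $\theta_{\chi}$ are among those of $\theta'_{\chi}$, with multiplicities.

Every irreducible character of $\mathrm{U}(N)$ has the form $\rho=s_{\lambda}\det^{-j}$ with $j\ge0$. We call $|\lambda|-jN$ its weight. By Lemma \ref{fourier}, $\rho(\theta_{\chi})=\hat t(\chi)$ on $\Xh_n$, where $t(y)=t_{\lambda}(y+j\kappa)$.

\smallskip
1. {\em The classes $\theta_{\chi}$ become equidistributed in $\mathrm{U}(N)$.} Let $\rho$ be nontrivial. If its weight is not zero, then $\int\rho(\theta_{\chi})=0$, as one sees by multiplying $\chi$ by $z^{\deg}$. If its weight is zero, then $\rho$ has dimension greater than one. So the simple sheaf $P_{\lambda}$ is not a skyscraper sheaf, and $t=O(Q^{-1/2})$ by (\ref{stalks}). Now (\ref{parseval}), with $a_2$ the indicator function of the origin, gives $\int\rho(\theta_{\chi})=O(Q^{-1/2})$.

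\smallskip
2. {\em Correlations.} Let $1\le k\le r$. For $x\in D(\F_{q^{nk}})$ put
$$E_x=x+F^nx+\dots+F^{n(k-1)}x\in D^{(k)}(\Fn).$$
Let $\mu_k(y)$ be the number of $x$ with $h_n(E_x)=y$, and let $\mu_k(Z)$ be the sum of $\mu_k$ over the $\Fn$-points of $Z$. The logarithmic derivative of the $L$-function shows that
$$\hat\mu_k(\chi)=-Q^{k/2}\,\tr(\theta_{\chi}'^{\,k})\qquad(\chi\in\Xh_n).$$
The total mass of $\mu_k$ is $O(Q^k)$, and $k<g$. So (\ref{parseval}) gives
\begin{equation}\label{energy}
\sum_y\mu_k(y)^2=O(Q^k).
\end{equation}
We claim that every irreducible character $\rho$ satisfies
\begin{equation}\label{correlation}
\int_{\Xh_n}\tr(\theta_{\chi}'^{\,k})\,\overline{\rho(\theta_{\chi})}=O\Big(Q^{-1/2}+Q^{-k}\sum_{b\in B}\mu_k(W_k+b)\Big).
\end{equation}
The integral vanishes unless $\rho$ has weight $k$. In that case, by (\ref{parseval}), it equals
$$-Q^{-k/2}\sum_{b\in B}\sum_y\mu_k(y+b)\overline{t(y)}+O(Q^{(k-g)/2}).$$
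We split the sum over $y$ according to the strata in (\ref{stalks}), translated by $-j\kappa$. If $Z$ is a stratum of dimension $s$, then $\mu_k(Z+b)=O(Q^{(k+s)/2})$ by (\ref{energy}) and the Cauchy--Schwarz inequality. So each stratum other than the dense one contributes $O(Q^{-1/2})$. By Proposition \ref{support}, the dense stratum has dimension $d\ge k$. If $d>k$, it contributes $O(Q^{-k/2}Q^kQ^{-d/2})=O(Q^{-1/2})$. If $d=k$, it is contained in $W_k$, and it contributes the second term of (\ref{correlation}). This proves the claim.

\smallskip
3. {\em There are $k\le r$ and $b\in B$ such that $Q^{-k}\mu_k(W_k+b)$ does not tend to zero.} Suppose not. The traces of $\theta_{\chi}'^{\,k}$ are bounded by $N'$. So (\ref{correlation}) and the Peter--Weyl theorem show that
\begin{equation}\label{vanishing}
\int_{\Xh_n}\tr(\theta_{\chi}'^{\,k})\,w(\theta_{\chi})\longrightarrow0\qquad(1\le k\le r)
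\end{equation}
for every continuous class function $w$ on $\mathrm{U}(N)$. Consider the Fej\'er kernel
$$\Psi(z)=\frac1{r+1}|1+z+\dots+z^r|^2=1+2\sum_{k=1}^r\Big(1-\frac k{r+1}\Big)\mathrm{Re}\,z^k$$
on the unit circle. It is nonnegative, so $\tr\,\Psi(\theta'_{\chi})\ge\tr\,\Psi(\theta_{\chi})$. At the identity of $\mathrm{U}(N)$ the function $\tr\,\Psi$ takes the value $(r+1)N\ge N'+N$. Choose $w\ge0$ with Haar integral one, supported where $\tr\,\Psi\ge N'+1$. Then
$$\int_{\Xh_n}\tr\,\Psi(\theta'_{\chi})\,w(\theta_{\chi})\ \ge\ (N'+1)\int_{\Xh_n}w(\theta_{\chi}).$$
By step 1 the right side tends to $N'+1$. By step 1 and (\ref{vanishing}) the left side tends to $N'$. This is a contradiction.

\smallskip
4. {\em Construction of the morphisms.} A divisor equals $E_x$ for at most $k$ points $x$. So Proposition \ref{approx} applies to $V=D^{(k)}$, $A=J_C$ and $X=W_k+b$. It gives $Y\subset W_k+b$ with stabilizer $S$, and morphisms $f_n:D^{(k)}\to Y/S$ for infinitely many $n\in\Nh$. Let $v_n:J_D\to J_C/S$ be the linear part of $f_n$. By Lemma \ref{bounded} there is $M$ such that $v_n$ agrees with $h_n$ modulo $S$ on $M\cdot J_D(\Fn)$ for large $n$.

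By (a), the number of $\Fn$-points in the image of $v_n$ is then at least a positive constant times $Q^{g-\dim S}$. An abelian variety of dimension $a$ has at most $(Q^{1/2}+1)^{2a}$ such points, so $v_n$ is surjective for large $n$. Hence the image of $f_n$ is a translate of the $k$-fold sum of an irreducible curve $Y_n$ whose differences generate $J_C/S$, namely the image of $D$ under $v_n$. This sum has dimension $\min(k,g-\dim S)$. On the other hand
$$\dim Y/S\le k-\dim S<g-\dim S.$$
It follows that $\dim S=0$ and $Y=W_k+b$. Thus $S=0$, and the $k$-fold sum of $Y_n$ is a translate of $W_k$. By Lemma \ref{summand} and (\ref{ratio}), $Y_n$ is a translate of $C$. So $v_n=u_{n*}$ for a nonconstant morphism $u_n:\bar D\to\bar C$.
\end{proof}

\section{Galois groups of function fields}

For a torsion abelian group $P$ we write $P'$ for its prime-to-$p$ part, and we put $\hZ'=\prod_{\ell\ne p}\Z_{\ell}$. Wild ramification gives us no control over the $p$-primary part of a class group. The following lemma lets us keep that part bounded.

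\begin{lemma}\label{ppart}
Let $A$ be an abelian variety over $\F_q$ and $m\ge1$. Let $\Nh_m$ consist of the products of $m$ with the prime-to-$p$ parts of the factorials. Then the $p$-primary part of $A(\Fn)$ is the same for all large $n\in\Nh_m$, and the union of the groups $A(\Fn)'$ for $n\in\Nh_m$ is divisible.
\end{lemma}
\begin{proof}
Frobenius acts on the $p$-primary part of $A(\oF)$ through a group $\GL_s(\Z_p)$. For all large $n\in\Nh_m$ the elements $F^n$ topologically generate the same pro-$p$ subgroup, so they have the same fixed points. The union of the fields $\Fn$ has a pro-$p$ absolute Galois group. Taking invariants under this group is exact on prime-to-$p$ torsion modules, and $A(\oF)'$ is divisible.
\end{proof}

\subsection{Embeddings and Tate modules}

Let $E$ be a function field in one variable over $\oF$. Let $T(E)$ be the Galois group of its maximal unramified abelian prime-to-$p$ extension. This is the prime-to-$p$ Tate module of the Jacobian. An embedding $\iota:E\to E'$ of two such fields need not be $\oF$-linear, but it induces a restriction map $\iota_*:T(E')\to T(E)$. The embeddings $\iota$ and $\iota^p:x\mapsto\iota(x)^p$ induce the same map. Every embedding is of the form $\iota^{p^i}$ for a unique separable $\iota$ and a unique $i\geq0$.

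Write $E=\oF(C)$ and $E'=\oF(D)$ for curves over $\F_q$. Let $\Phi$ be the automorphism of $E'$ which is the identity on $\F_q(D)$ and the $q$th power on $\oF$. Its powers $\Phi^a$ are defined for $a\in\hZ$, and $\Phi\circ F^*$ is the $q$th power map of $E'$. For any $\iota$, some $\iota^{p^i}$ is $\F_q$-linear. Then there are $a\in\hZ$ and a nonconstant morphism $f:\bar D\to\bar C$ with
\begin{equation}\label{twist}
\iota^{p^i}=\Phi^{-a}\circ f^*,\qquad\text{and hence}\qquad\iota_*=f_*F^a.
\end{equation}
Conversely, every pair $(f,a)$ arises from a separable $\iota$. Two pairs arise from the same one exactly if they are equivalent under the relation generated by $(f\circ F,a)\sim(f,a+1)$.

\begin{lemma}\label{rigid}
If $E$ has genus at least two, then a separable embedding $\iota:E\to E'$ is determined by $\iota_*$.
\end{lemma}
\begin{proof}
We use a counting argument of the kind found in \cite{stix}. Suppose that $f_{1*}F^{a_1}=f_{2*}F^{a_2}$, and put $b=a_1-a_2$, so that $f_{2*}=f_{1*}F^b$. Let $f_1$ and $f_2$ be defined over $\F_{q^m}$. For $n\in\Nh_m$ choose an integer $i\equiv b$ modulo $n$ with $|i|\le n/2$. By symmetry we may assume $i\ge0$.

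The homomorphism $f_{2*}-f_{1*}F^i$ kills $J_D(\Fn)'$. By Lemma \ref{ppart}, the morphism $f_2-f_1F^i:\bar D\to\bar J_C$ therefore takes a bounded number of values on $D(\Fn)$. Its degree with respect to a fixed polarization is $O(q^{n/2})$. For large $n$ it must be constant. The constant is zero, since no nonzero translation preserves $C$. So $f_2=f_1F^i$, and $f_{1*}F^{b-i}=f_{1*}$.

It follows that $F^{m(b-i)}$ acts trivially on the open subgroup $f_{1*}T(E')$ of $T(E)$, and hence on $T(E)$. By the Weil pairing, the corresponding automorphism of $\oF$ fixes all roots of unity. Thus $m(b-i)=0$ in $\hZ$, so $b=i$ and the two pairs are equivalent.
\end{proof}

\subsection{Open homomorphisms}

Let $\varphi$ be as in Theorem \ref{main}. Replacing $L$ by a finite extension in $\Omega$, we assume that $\varphi$ is surjective. For an open subgroup $H$ of $\Gal(\Omega/L)$, let $C_H$ and $D_H$ be the smooth projective curves whose function fields are the fixed fields of $H$ and of $\varphi^{-1}H$. They have the same field of constants. Let $E_H\subset\Omega$ and $E'_H\subset K^s$ be the composita of these function fields with $\oF$.

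\begin{lemma}\label{weights}
The map $\varphi$ induces a surjection $\alpha_H:T(E'_H)\to T(E_H)$.
\end{lemma}
\begin{proof}
The group $\Gal(K^s/E'_H)$ maps onto $\Gal(\Omega/E_H)$, which maps onto $T(E_H)$ because $\Omega$ is admissible. The image of an inertia group in $T(E_H)$ is a quotient of the tame inertia group $\hZ'(1)$. If $\F_q$ is the field of constants, some power $F^m$ of Frobenius therefore acts on this image as multiplication by $q^m$. But $T(E_H)$ is torsion free, and the eigenvalues of $F^m$ on it have absolute value $q^{m/2}$. So the image is trivial.
\end{proof}

We call $H$ {\em good} if it is normal and the pair $(C_H,D_H)$ satisfies the assumptions on $(C,D)$ in Theorem \ref{abelian}.

\begin{lemma}\label{cofinal}
Every open subgroup of $\Gal(\Omega/L)$ contains a good one.
\end{lemma}
\begin{proof}
We may start from an open normal subgroup $H_0$ such that $C_{H_0}$ has genus at least two. By Lemma \ref{weights}, so does $D_{H_0}$. Let $l\ne p$ be an odd prime. The maximal unramified abelian extension of exponent $l$ of $E_{H_0}$ is Galois over $L$. So it equals $E_H$ for an open normal subgroup $H\subset H_0$. By Lemma \ref{weights}, $E'_H/E'_{H_0}$ is unramified of the same degree. Hence the ratio $(g'-1)/(g-1)$ is the same for $H$ as for $H_0$, while $g$ tends to infinity with $l$. So (\ref{ratio}) holds for large $l$.

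Finally, $\bar C_H$ has an automorphism of order $l$ without fixed points. A hyperelliptic curve has no such automorphism: it would fix a point of the quotient line, and then also the one or two points above it.
\end{proof}

\begin{prop}\label{level}
If $H$ is good, then $\alpha_H=\iota_{H*}$ for a separable embedding $\iota_H:E_H\to E'_H$.
\end{prop}
\begin{proof}
Write $C$, $D$ and $\alpha$ for $C_H$, $D_H$ and $\alpha_H$, and let $\F_q$ be the field of constants. Since $\alpha$ commutes with Frobenius, it lies in $\Hom_{\F_q}(J_D,J_C)\otimes\hZ'$ by Tate's theorem \cite{tate}. In particular it acts on $J_D(\oF)'$. Fix $m\ge1$. By Lemma \ref{ppart}, the $p$-primary part $B$ of $J_C(\Fn)$ is the same for all large $n\in\Nh_m$. We verify the hypotheses of Theorem \ref{abelian} for these $n$.

By unramified class field theory and Lemma \ref{weights}, $\varphi$ induces a surjection
\begin{equation}\label{cft}
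\Pic_D(\Fn)\longrightarrow\Pic_C(\Fn)/B
\end{equation}
which preserves degrees and commutes with $\Gal(\Fn/\F_q)$. On $J_D(\Fn)'$, which is the group of coinvariants of $F^n$ on $T(E'_H)$, it is given by $\alpha$. Choose a homomorphism $J_D\to J_C$ over $\F_q$ which agrees with $\alpha$ on $J_D(\Fn)'$. Fix an $\F_q$-rational class of degree one on $D$. Its image under (\ref{cft}) is Galois invariant. It is therefore represented by an $\F_q$-rational class on $C$, because $B$ has the Galois stable complement $J_C(\Fn)'$. These choices define a degree preserving homomorphism $h_n:\Pic_D\to\Pic_C$ over $\F_q$ which induces (\ref{cft}). It satisfies (a).

Let $\chi$ be as in (b). We regard it as a character of the subgroup of $H$ which fixes $\Fn$, and we let $H_{\chi}$ be its kernel. Then $\bar C_{H_{\chi}}\to\bar C$ and $\bar D_{H_{\chi}}\to\bar D$ are the cyclic \'etale coverings defined by $\chi$ and $\chi\circ h_n$. The dual of the surjection $\alpha_{H_{\chi}}$ is a $\varphi$-equivariant injection $H^1(\bar C_{H_{\chi}},\Ql)\to H^1(\bar D_{H_{\chi}},\Ql)$. On isotypic parts it gives an injection
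$$H^1(\bar C,\Lh_{\chi})\longrightarrow H^1(\bar D,\Lh_{\chi\circ h_n})$$
which commutes with Frobenius. The two $L$-functions are the reversed characteristic polynomials of Frobenius on these spaces, so (b) holds.

Theorem \ref{abelian} now provides $M$ and morphisms $u_n$. By Lemma \ref{ppart}, $J_D(\F_{q^m})'$ is contained in $M\cdot J_D(\Fn)'$ for large $n\in\Nh_m$. So for every $m$ there is a nonconstant morphism $u:\bar D\to\bar C$ with $u_*=\alpha$ on $J_D(\F_{q^m})'$. By the theorem of de Franchis and Severi, all nonconstant morphisms $\bar D\to\bar C$ have the form $f\circ F^a$, with $a\ge0$ and $f$ in a finite set. The set of maps $f_*F^a$ with $f$ in this finite set and $a\in\hZ$ is compact, so it contains $\alpha$. By (\ref{twist}) this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be good and $\sigma\in G_K$. The separable embeddings $\sigma\circ\iota_H$ and $\iota_H\circ\varphi(\sigma)$ of $E_H$ into $E'_H$ induce the same map $T(E'_H)\to T(E_H)$, because $\alpha_H$ is $\varphi$-equivariant. By Lemma \ref{rigid} they are equal. If $H_1\subset H$ are both good, then $\iota_H$ and the restriction of $\iota_{H_1}$ to $E_H$ induce the same map $T(E'_{H_1})\to T(E_H)$, so they are equal as well. By Lemma \ref{cofinal}, the $\iota_H$ define a separable embedding $\iota:\Omega\to K^s$ with $\sigma\circ\iota=\iota\circ\varphi(\sigma)$.

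Any separable embedding with this property maps $E_H$ into $E'_H$ and induces $\alpha_H$. So uniqueness also follows from Lemma \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{curves}]
Let $K$ and $L$ be the function fields of $U$ and $X$, and write $\Pi(X)=\Gal(\Omega/L)$. A hyperbolic curve over $\oF$ has a Galois \'etale covering of degree prime to $p$ and genus at least two, so $\Omega$ is admissible in all three cases. Theorem \ref{main}, applied to $G_K\to\Pi(U)\to\Pi(X)$, gives a separable embedding $\iota$. Some $\iota^{p^i}$ is $\F_q$-linear. Its restriction to $L$ defines an $\F_q$-morphism $f$ between the smooth completions, which induces the given homomorphism up to conjugation.

If $f$ sent a point of $U$ to a cusp of $X$, then the inertia group at that point would map onto an open subgroup of the inertia group of the cusp in $\Pi(X)$. The first group is trivial in $\Pi(U)$ and the second is infinite. So $f(U)\subset X$. Conjugating the homomorphism changes $\iota$ by an element of $\Gal(\Omega/L)$, and so does not change $\iota|_L$. This gives the uniqueness.
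\end{proof}

\subsection{Homotopy fixed points of constant curves}

We come back to the question of the introduction. Let $C$ and $D$ be smooth projective geometrically connected curves over $\F_q$, with $C$ of genus at least two, and let $K=\F_q(D)$. Since $C$ is proper, $\pi_1C_K=\pi_1C\times_{G_{\F_q}}G_K$. By \cite{quick}, \S 3.2, the set $\pi_0(\chEt C_{K^s})^{hG_K}$ is thus the set of homomorphisms $G_K\to\pi_1C$ over $G_{\F_q}$, up to conjugation by $\pi_1\bar C$. Conjugation by $\pi_1C$ gives an action of $\hZ=G_{\F_q}$ on this set, which extends the action of Frobenius on $C(K)$.

\begin{cor}\label{fixedpoints}
The classes in $\pi_0(\chEt C_{K^s})^{hG_K}$ with open image are exactly the $\hZ$-translates of the classes of nonconstant points of $C(K)$. They are in bijection with the pairs
$$(f,a)\in\big(C(K)\setminus C(\F_q)\big)\times\hZ$$
modulo the relation generated by $(F\circ f,a)\sim(f,a+1)$.
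\end{cor}
\begin{proof}
Write $\pi_1C=\Gal(\Omega/L)$. By Theorem \ref{main}, the open homomorphisms over $G_{\F_q}$ correspond to the separable embeddings $\Omega\to K^s$ which send $L$ into $K$. Two of them are conjugate under $\pi_1\bar C$ exactly if the embeddings agree on $L\oF$. The separable embeddings $L\oF\to K\oF$ which send $L$ into $K$ are described by the pairs $(f,a)$ of (\ref{twist}) with $f$ defined over $\F_q$.
\end{proof}

When the local points are given in advance, the abelian part of the argument suffices. We obtain the case of constant curves in the conjecture of Poonen and Voloch \cite{pv}. Creutz and Voloch \cite{cv1} proved it when $D$ has smaller genus than $C$.

\begin{theorem}\label{brauer}
The set $C(K)$ is dense in the Brauer--Manin set $C(\A_K)^{\mathrm{Br}}$.
\end{theorem}
\begin{proof}
Embed $C$ in $J_C$ by a rational class of degree one. We use two results from \cite{cv1}. The Brauer--Manin set lies in the closure of $J_C(K)$ in $J_C(\A_K)$. Moreover, each of its points $(x_v)$ either lies in $C(K)$ or has $x_v\in C(\F_v)$ for all $v$, where $\F_v\subset K_v$ is the field of constants.

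A point of the second kind is thus a Galois equivariant map $\psi:D(\oF)\to C(\oF)$ which agrees on each $D(\Fn)$ with an $\F_q$-morphism $h_n:D\to J_C$. If $\psi$ is constant, the point lies in $C(\F_q)$. Assume it is not constant. Apply Proposition \ref{approx} with $V=D$, $X=C$ and $\Nh$ the set of factorials. Here $Y$ is a point or $C$, so $S=0$ and we get morphisms $f_n:D\to C$. The group $J_D(\oF)$ is divisible. So Lemma \ref{bounded} shows that, for each $m$ and suitable large $n$, the difference $\psi-f_n$ takes a constant value $c$ on $D(\F_{q^m})$.

For a large factorial $m$ the morphism $f_n$ is then nonconstant. Hence $Y=C$ and $f_n\in C(K)$. The separable degree of $f_n$ is bounded, so $f_n$ takes at least three values on $D(\F_{q^m})$. For $c\ne0$ the equation $x-y=c$ has at most two solutions in $C\times C$. Therefore $c=0$. If the degree of $v$ divides $m$, then $F^m\circ f_n$ agrees with $x_v$ to order at least $q^m$ at $v$. These points of $C(K)$ converge to $(x_v)$ as $m$ runs through the factorials.
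\end{proof}

\end{document}
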